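\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\polylog}{\mathrm{polylog}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{A Dynamic Algorithm for $(1+\eps)$-Spectral Sparsification\\ Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a weighted graph $G$ on $n$ vertices that undergoes edge insertions and deletions. The task is to maintain a sparse reweighted subgraph $H$ with $x^TL(H)x=(1\pm\eps)\,x^TL(G)x$ for all $x\in\mathbb{R}^n$. Abraham, Durfee, Koutis, Krinninger and Peng achieved update time $\mathrm{poly}(\log n,1/\eps)$ when the updates are fixed in advance. When the updates may depend on $H$, the best approximation factors known with polylogarithmic update time were $O(\log n)$ for cuts and $\polylog(n)$ for general vectors.

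We obtain the factor $1+\eps$, even against an adversary who sees every random bit drawn so far. For polynomially bounded weights our sparsifier has $\Ot(n\eps^{-2})$ edges, which is optimal up to logarithmic factors. The update time is $\Ot(\eps^{-2})$ in the worst case and $\Ot(\eps^{-1})$ amortized. We build on the spectral sketch of Chen, Qin, Woodruff and Zhang, which stores the degrees of an expander and samples only the off-diagonal part of its Laplacian. We show that under local resampling an adversary can do little harm to the off-diagonal part, and that a greedy rule keeps the sampled degrees close to the stored ones.
\end{abstract}

\section{Introduction}
Given a weighted graph $G$ on $n$ vertices, an \emph{$\eps$-sparsifier} of $G$ is a reweighted subgraph $H$ whose Laplacian satisfies
\[
(1-\eps)\,x^TL(G)x\ \le\ x^TL(H)x\ \le\ (1+\eps)\,x^TL(G)x\qquad\text{for all }x\in\mathbb{R}^n .
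\]
Taking $x\in\{0,1\}^n$ shows that $H$ preserves all cuts \cite{BK96}. Sparsifiers with $\Ot(n\eps^{-2})$ edges can be found in nearly linear time \cite{ST11,SS11}. It is also known that $O(n\eps^{-2})$ edges suffice \cite{BSS12}, and that this is essentially optimal even for cuts \cite{ACK16}.

In the \emph{fully dynamic} problem, $G$ changes one edge at a time and we must keep $H$ up to date. A randomized algorithm for this problem may face two kinds of adversary:
\begin{enumerate}
\item an \emph{oblivious} adversary, who fixes all updates in advance;
\item an \emph{adaptive} adversary, who chooses each update after looking at the current output.
\end{enumerate}
The second model is the relevant one when the sparsifier is a subroutine of an algorithm that uses $H$ to decide how to modify $G$.

For (1), Abraham, Durfee, Koutis, Krinninger and Peng \cite{ADK16} maintain an $\eps$-sparsifier in $\mathrm{poly}(\log n,1/\eps)$ amortized time per update. For cuts they obtain such a bound in the worst case.

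For (2), the known guarantees are far less accurate. The difficulty is that the output is the random sample itself, so the adversary can delete exactly the sampled edges. Bernstein, van den Brand, Probst Gutenberg, Nanongkai, Saranurak, Sidford and Sun \cite{BBG22} gave the first nontrivial algorithms. They maintain an $O(r)$-approximate cut sparsifier in $\Ot(n^{1/r})$ amortized time, which gives the factor $O(\log n)$ in polylogarithmic time. They also maintain a $\polylog(n)$-approximate spectral sparsifier in polylogarithmic amortized time. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} made the update time polylogarithmic in the worst case, again with polylogarithmic approximation factors. One can also maintain just an expander decomposition and draw a fresh $\eps$-sparsifier from it on request \cite{BBG22}, but every request then takes time at least linear in $n$.

These results leave open whether the factor $1+\eps$ can be maintained against an adaptive adversary in polylogarithmic time. To our knowledge this was not known even for cuts, for constant $\eps$, and with amortized time.

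\medskip\noindent
{\bf Our Contributions.} We answer this question affirmatively. For weights in $[1,W]$ we explicitly maintain an $\eps$-sparsifier with $\Ot(n\eps^{-2}\log(2W))$ edges, with worst-case update time $\Ot(\eps^{-2})$ and amortized update time $\Ot(\eps^{-1})$ (Theorem~\ref{thm:main}). The same bounds apply to the number of changes made to $H$. The guarantees hold with high probability against a computationally unbounded adversary who sees the entire state of the algorithm. We have not optimized the logarithmic factors.

\medskip\noindent
{\it An $\Ot(\eps^{-1})$ amortized bound.}
Our starting point is the sketch of Chen, Qin, Woodruff and Zhang \cite{CQWZ14}; see also \cite{ACK16}. It cuts the graph into expanders and, in each of them, writes
\[
x^TLx=\sum_u \deg(u)\,x_u^2-2\sum_{\{u,v\}}w_{uv}\,x_ux_v .
\]
The first sum is stored exactly, and the second is estimated from a few sampled edges at each vertex. The error is small compared with $\sum_u\deg(u)x_u^2$, and Cheeger's inequality turns this into a relative error. The purpose there is to save space when only one vector $x$ is queried, a goal since pursued in streams as well \cite{DGL25,LNSW26}. We use the same separation for another purpose: the two sums react very differently to an adaptive adversary.

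Suppose that a vertex redraws the sample on all of its edges when these edges change. The sampled edges between two sets $S$ and $S'$ then depend only on the last times at which the vertices of $S\cup S'$ redrew. The adversary can choose these times, but each takes only $O(\log n)$ bits to describe. With polylogarithmically many samples per vertex we can afford a union bound over all choices. This controls the second sum, provided that the sampled degrees are not too large.

No such argument works for the first sum. The sampled degree of a vertex $v$ depends on the times of all its neighbors, and the adversary can drive it to zero by making the sampled neighbors of $v$ redraw. A sketch can use the stored degrees in place of the sampled ones, but a sparsifier has to be a graph. We therefore use the stored degrees as targets. After each forced redraw we redraw one more vertex, namely the one whose sampled degree is furthest from its target. Such a repair disturbs other vertices, and our main technical step is to show that the disturbances never build up. We prove that in every window of time, few of the redrawn vertices can have an error noticeably above the largest error at the start of the window. Each further increase of the largest error must then happen in a window half as long as the previous one, so there are only $O(\log n)$ increases.

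\medskip\noindent
{\it An $\Ot(\eps^{-2})$ worst-case bound.}
Worst-case bounds are usually obtained by building a new structure in the background and then switching to it. We cannot switch at once, since that changes too many edges of $H$. Nor can we output both structures for a while, since that loses a factor of two. However, the error bound of our sampler holds for every subgraph of the graph on which it was built. So we can hand edges from the old sampler to the new one, one at a time, and $H$ stays accurate throughout.

\medskip\noindent
{\it Ideas taken from earlier work.}
Sparsifying through expanders goes back to Spielman and Teng \cite{ST11}. The reduction of the dynamic problem to expanders of nearly uniform degree, and the resampling of all edges at a vertex, come from \cite{BBG22}. That paper controls the sampled degrees by a fixed resampling schedule, which loses a logarithmic factor. Resampling the variables of a violated constraint is the idea of Moser and Tardos \cite{MT10}, and an amortized dynamic version of their method appears in \cite{HMR26}. Always resetting the largest counter is a deamortization device of \cite{LO88,DS87}, although there a reset does not disturb the other counters. Bounding a spectral norm through pairs of sets follows \cite{BN04,BL06}, and was applied to static sparsifiers with additive error in \cite{BST19}. Our rebuilding schemes are variants of those in \cite{BS80,OL81}.

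\section{Preliminaries}
\paragraph{Notations and definitions.}
The graph $G$ is simple, has a fixed set of $n$ vertices, and is initially empty. An update either inserts an edge with a weight in $[1,W]$ or deletes an edge. A pair that is inserted again counts as a new edge. For a weighted edge set $F$, its Laplacian is defined by $x^TL(F)x=\sum_{\{u,v\}\in F}w_{uv}(x_u-x_v)^2$. We write $\|\cdot\|$ for the Euclidean and spectral norms. Logarithms are to base $2$, and $\Ot$ hides factors $\polylog(n)$. We assume that $n$ is larger than a suitable constant and that $1/n\le\eps<1$, since otherwise we can take $H=G$.

Before each update the adversary sees all random bits drawn so far, but not future ones. The number of updates is polynomial in $n$. \emph{With high probability} means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance. All our guarantees, including the time bounds, hold with high probability simultaneously for all updates. Arithmetic on weights and drawing a geometric random variable take unit time. Sets are stored in balanced search trees.

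An unweighted graph is a \emph{$\phi$-expander} if every vertex set $S$ has at least $\phi\min\{\vol(S),\vol(\bar S)\}$ boundary edges, where $\vol$ is the sum of the degrees. Cheeger's inequality states that the normalized Laplacian of such a graph, if it has no isolated vertices, has spectral gap at least $\phi^2/2$. Since all degrees are at least $1$, we get the following.

\begin{lemma}[Cheeger's inequality, see \cite{Chu97}]\label{lem:cheeger}
Let $Y$ be a $\phi$-expander without isolated vertices. For every vector $y$ there is a number $\mu$ with $\sum_a(y_a-\mu)^2\le 2\phi^{-2}\,y^TL(Y)y$.
\end{lemma}

\begin{lemma}[Expander decomposition \cite{SW19}]\label{lem:decomp}
Given an unweighted graph with $m$ edges and $\phi\in(0,1)$, a randomized algorithm partitions the vertices into clusters in time $O(\phi^{-1}m\log^4m)$. With high probability, each cluster induces a $\phi$-expander, and $O(\phi m\log^3m)$ edges join different clusters.
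\end{lemma}

If a vertex is isolated within its cluster, we make it a cluster of its own.

\begin{lemma}[Expander pruning \cite{SW19}]\label{lem:prune}
Given a $\phi$-expander with $m$ edges and an online sequence of at most $\phi m/10$ edge deletions, a deterministic algorithm maintains a growing vertex set $P$, initially empty, with the following properties. After $i$ deletions, the volume of $P$ in the original graph is at most $8i/\phi$, the current graph with $P$ removed is a $\phi/6$-expander, and the total time spent is $O(i\phi^{-2}\log m)$.
\end{lemma}

\begin{lemma}[Freedman's inequality \cite{Fre75}]\label{lem:freedman}
Let $\xi_1,\xi_2,\dots$ be a finite martingale difference sequence with $|\xi_i|\le\beta$, whose conditional variances always sum to at most $v$. Then $\Pr[\,|\sum_i\xi_i|\ge a\,]\le2\exp(-a^2/(2v+2\beta a/3))$ for all $a>0$.
\end{lemma}

The next lemma is a simple form of results in \cite{BN04,BL06}. It is proved in the Appendix.

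\begin{lemma}\label{lem:norm}
Let $M$ be an $N\times N$ matrix with $|\one_S^TM\one_{S'}|\le\alpha\sqrt{|S||S'|}$ for all sets $S,S'$. Then $\|M\|\le2\alpha(1+\ln N)$.
\end{lemma}

\section{A Basic Dynamic Algorithm}
This section proves the amortized bound. We first obtain an additive guarantee for graphs of bounded degree, and then use expanders to make it multiplicative.

\subsection{Special Graphs}\label{sec:sampler}
\begin{definition}[Host]
A \emph{$\Delta$-host} is a simple graph $K$ on a set $U$ of at most $3n$ vertices, with at most $\Delta$ edges at each vertex and all weights in $[1,2)$.
\end{definition}

We are given a $\Delta$-host and an accuracy parameter $\eta\in(0,1)$. A set $A$ of \emph{active} edges of the host is initially empty. An adaptive adversary makes at most $n^3$ updates, each of which adds an edge to $A$ or removes one. We want to approximate $L(A)$ within $\eta\Delta$ in spectral norm. Set
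\[
\theta=\frac{\eta}{c_1\log n},\qquad k=\lceil c_2\,\theta^{-2}\log n\rceil,\qquad b=\lceil\theta k\rceil,\qquad p=\frac{k}{\Delta},
\]
where $c_1$ and $c_2$ are large enough constants. If $\Delta\le k$ we output $A$ itself, so assume $p<1$.

The algorithm keeps a set $B$ of \emph{committed} edges, which is a delayed copy of $A$, and a \emph{sample} $X\subseteq B$. Both are initially empty. An edge is \emph{pending} if it belongs to exactly one of $A$ and $B$. For a host edge $e$ and a vertex $u$ put
\[
z(e)=w_e\bigl(\one[e\in X]-p\,\one[e\in B]\bigr),\qquad \delta(u)=\sum_{e\ni u}z(e).
\]
We call $\delta(u)$ the \emph{imbalance} of $u$. It is the sampled degree of $u$ minus its target. To \emph{refresh} a vertex $u$, we treat every host edge $e$ at $u$ as follows. We remove $e$ from $B$ and from $X$. Then, if $e\in A$, we put $e$ into $B$, and we also put it into $X$ with probability $p$, using a new independent coin. Updates are handled by Algorithm~\ref{alg:sampler}. The output is $X\cap A$, where edge $e$ gets weight $w_e/p$.

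\begin{algorithm}[t]
\KwIn{A host edge $e$ to be added to $A$ or removed from $A$}
Apply the change to $A$\;
\If{some endpoint $u$ of $e$ has at least $b$ pending edges}{
  Refresh $u$\;
  Refresh a vertex $v$ that maximizes $|\delta(v)|$\;
}
\caption{{\bf Update-Sampler}($e$)}\label{alg:sampler}
\end{algorithm}

After each update every vertex has fewer than $b$ pending edges. Indeed, only the endpoints of $e$ can reach $b$, and refreshing either of them makes $e$ non-pending.

We number the refreshes $1,2,\dots$ and call them \emph{steps}. There are at most $T=2n^3$ steps. The odd steps are those of Line 3, and the even steps are the greedy ones of Line 4. Let $u_i$ be the vertex refreshed in step $i$. A subscript $t$ refers to the state just after step $t$, and $t=0$ is the initial state. Note that $z$ and $\delta$ change only during steps. Let
\[
\Lambda_t=\max_u|\delta_t(u)|,\qquad
Z_{i,e}=\begin{cases}z_i(e)&\text{if step $i$ takes place and }u_i\in e,\\ 0&\text{otherwise (including $i=0$).}\end{cases}
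\]
Let $r_t(u)$ be the last step $i\le t$ with $u_i=u$, or $0$ if there is none. The value of an edge changes only when an endpoint is refreshed, so
\begin{equation}\label{eq:time}
z_t(e)=Z_{\max\{r_t(u),\,r_t(v)\},\,e}\qquad\text{for }e=\{u,v\}.
\end{equation}

\begin{lemma}\label{lem:tail}
Fix coefficients $c_{i,e}\in[-2,2]$, at most $\sigma\Delta$ of which are nonzero. Against any adversary and for all $a>0$,
\[
\Pr\Bigl[\Bigl|\sum_{i,e}c_{i,e}Z_{i,e}\Bigr|\ge a\Bigr]\le2\exp\Bigl(-\frac{a^2}{32\sigma k+3a}\Bigr).
\]
\end{lemma}
\begin{proof}
Order the pairs $(i,e)$ by step, and then by edge. The vertex $u_i$ and the set $A$ are determined before the coins of step $i$ are tossed. Given the past, $Z_{i,e}$ is therefore either identically zero or equal to $w_e(\xi-p)$ for a new Bernoulli variable $\xi$ of mean $p$. So the terms form a martingale difference sequence. Each has absolute value at most $4$ and conditional variance at most $16p$. Apply Lemma~\ref{lem:freedman} with $v=16p\sigma\Delta=16\sigma k$.
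\end{proof}

The coefficients in Lemma~\ref{lem:tail} must not depend on the execution. We will use it with a union bound over short descriptions of what the execution did. We begin with the degrees.

\begin{lemma}\label{lem:window}
With high probability, for all steps $0\le s<t$, fewer than $(t-s)/8$ of the steps $i\in(s,t]$ satisfy
\begin{equation}\label{eq:bad}
|\delta_{i-1}(u_i)|>\Lambda_s+\theta k .
\end{equation}
\end{lemma}
\begin{proof}
A \emph{record} of length $q\ge1$ consists of the following data:
\begin{itemize}
\item integers $0\le s<t\le T$ with $t-s=q$, and vertices $v_{s+1},\dots,v_t$, not necessarily distinct;
\item a number $r(v)\in\{0,\dots,s\}$ for each vertex $v$ in this list;
\item a set $I\subseteq(s,t]$ with $|I|\ge q/8$, and a sign $\tau_i\in\{-1,1\}$ for each $i\in I$.
\end{itemize}
There are $n^{O(q)}$ records of length $q$, with an absolute constant in the exponent.

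Fix a record and $i\in I$. Let $E_i$ be the set of host edges $e\ni v_i$ such that $v_j\in e$ for some $j\in(s,i)$, and let $j(i,e)$ be the largest such $j$. For $e\in E_i$ we define the term $Z_{j(i,e),e}$. If $v_i$ occurs among $v_{s+1},\dots,v_{i-1}$, put
\[
Q_i=\sum_{e\in E_i}Z_{j(i,e),e}.
\]
Otherwise both endpoints of each $e\in E_i$ are in the list. Let $r(e)$ be the larger of their two numbers, and put
\[
Q_i=\sum_{e\in E_i}\bigl(Z_{j(i,e),e}-Z_{r(e),e}\bigr).
\]

No variable occurs twice in $Q=\sum_{i\in I}\tau_iQ_i$. A variable $Z_{j,e}$ with $j>s$ can occur only for the first $i>j$ with $v_i\in e$. A variable $Z_{r(e),e}$ can occur only for the first $i$ by which both endpoints of $e$ have appeared in the list. Thus $Q$ is a sum of at most $2|I|\Delta$ distinct variables, with signs that depend only on the record. By Lemma~\ref{lem:tail},
\[
\Pr\bigl[Q\ge\theta k|I|\bigr]\le2\exp(-\theta^2k|I|/67)\le2\exp(-\theta^2kq/536).
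\]
Since $\theta^2k\ge c_2\log n$, a union bound shows that with high probability $Q<\theta k|I|$ for every record of every length.

Suppose now that the claim fails for some $s<t$. Form the record with $v_i=u_i$ and $r(v)=r_s(v)$, where $I$ is the set of steps that satisfy \eqref{eq:bad}. Let $i\in I$. If $u_i$ was refreshed in $(s,i)$, then $E_i$ contains all edges at $u_i$, and \eqref{eq:time} gives $Q_i=\delta_{i-1}(u_i)$. If it was not, then only the edges of $E_i$ have changed their values at $u_i$ since step $s$, and \eqref{eq:time} gives $Q_i=\delta_{i-1}(u_i)-\delta_s(u_i)$. In both cases \eqref{eq:bad} implies $|Q_i|>\theta k$. Taking $\tau_i$ to be the sign of $Q_i$ gives $Q>\theta k|I|$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:balance}
With high probability, $\Lambda_t\le4\theta k\log n\le k$ for all $t$.
\end{lemma}
\begin{proof}
Assume the conclusion of Lemma~\ref{lem:window}, and let $h=\lceil\log T\rceil$. Suppose that $\Lambda_t>h\theta k$ for some odd $t$. For $j=0,\dots,h$, let $s_j$ be the last time $s\le t$ with $\Lambda_s\le j\theta k$. It exists because $\Lambda_0=0$. Then $s_0\le s_1\le\dots\le s_h<t$, so the numbers $q_j=t+1-s_j$ all lie in $[2,T]$.

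Fix $j<h$ and an odd time $t'\in(s_{j+1},t]$. Step $t'+1$ is greedy, so
\[
|\delta_{t'}(u_{t'+1})|=\Lambda_{t'}>(j+1)\theta k\ge\Lambda_{s_j}+\theta k .
\]
Since $t$ is odd, there are at least $(q_{j+1}-1)/2\ge q_{j+1}/4$ such times. Lemma~\ref{lem:window} for the window $(s_j,t+1]$ says that there are fewer than $q_j/8$. Hence $q_{j+1}<q_j/2$ for all $j<h$. This gives $q_h<T/2^h\le1$, a contradiction. So $\Lambda_t\le h\theta k$ for all odd $t$.

Now let $t>0$ be even. The host is simple, so step $t$ changes the imbalance of each vertex other than $u_t$ by at most $2$. Also $\delta_t(u_t)=\sum_{e\ni u_t}Z_{t,e}$. By Lemma~\ref{lem:tail} with $\sigma=1$ and a union bound over steps and vertices, with high probability all such sums have absolute value at most $\theta k$. Thus $\Lambda_t\le h\theta k+2\le4\theta k\log n$. This is at most $k$ when $c_1\ge4$.
\end{proof}

Since $p\sum_{e\in B,\,e\ni u}w_e\le2k$, Lemma~\ref{lem:balance} implies that at all times and for every vertex $u$,
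\begin{equation}\label{eq:rows}
\sum_{e\in X,\ e\ni u}w_e\le3k\qquad\text{and}\qquad\sum_{e\ni u}|z(e)|\le5k .
\end{equation}

We turn to the off-diagonal part. Let $M_t$ be the symmetric $U\times U$ matrix with entry $z_t(\{u,v\})$ at each host edge $\{u,v\}$ and zeros elsewhere.

\begin{lemma}\label{lem:off}
With high probability, $\|M_t\|=O(\theta k\log n)$ for all $t$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:norm} and symmetry, it is enough to show that
\[
|\one_S^TM_t\one_{S'}|\le5\theta k\sqrt{|S||S'|}\qquad\text{whenever }1\le|S|\le|S'| .
\]
If $|S|<\theta^2|S'|$, then \eqref{eq:rows} bounds the left side by $5k|S|\le5\theta k\sqrt{|S||S'|}$.

Suppose that $|S|\ge\theta^2|S'|$. Fix $S$, $S'$ and a map $r:S\cup S'\to\{0,\dots,T\}$, and consider
\[
Q=\sum_{u\in S,\ v\in S',\ \{u,v\}\in K}Z_{\max\{r(u),r(v)\},\,\{u,v\}} .
\]
This sum has at most $|S|\Delta$ nonzero coefficients, each at most $2$. Let $a=\theta k\sqrt{|S||S'|}$, and note that $a\le k|S|$. Lemma~\ref{lem:tail} gives
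\[
\Pr[\,|Q|\ge a\,]\le2\exp\bigl(-a^2/(35k|S|)\bigr)=2\exp(-\theta^2k|S'|/35).
\]
There are $n^{O(q)}$ choices of $(S,S',r)$ with $|S'|=q$. So with high probability $|Q|<a$ for all of them. By \eqref{eq:time}, the choice $r=r_t$ gives $Q=\one_S^TM_t\one_{S'}$.
\end{proof}

The following theorem describes the resulting data structure, which we call a \emph{sampler}.

\begin{theorem}\label{thm:sampler}
Given a $\Delta$-host and $\eta\in(0,1)$, a sampler can be initialized in nearly linear time. Against an adaptive adversary, with high probability, it maintains a reweighted subgraph $H$ of $A$ with $\Ot(n\eta^{-2})$ edges such that $\|L(H)-L(A)\|\le\eta\Delta$. The update time is $\Ot(\eta^{-2})$ in the worst case and $\Ot(\eta^{-1})$ amortized.
\end{theorem}
\begin{proof}
The case $\Delta\le k$ is immediate. Otherwise the bound on the size follows from \eqref{eq:rows}. For the accuracy, we have
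\[
L(X)-pL(B)=\mathrm{diag}(\delta)-M ,
\]
where $M$ is the current matrix $M_t$. This has norm $O(\theta k\log n)$ by Lemmas~\ref{lem:balance} and~\ref{lem:off}. The matrix $L(X\cap A)-pL(A)$ differs from it by a Laplacian with signed weights on the pending edges. These weights have absolute value at most $2$, and each vertex has at most $b-1\le\theta k$ pending edges, so the difference has norm at most $4\theta k$. Dividing by $p$ gives $\|L(H)-L(A)\|=O(\theta\Delta\log n)$, which is at most $\eta\Delta$ for large $c_1$.

For the running time, each vertex stores an array of its host edges, its set of pending edges and its set of sampled edges. The values $|\delta(u)|$ are kept in a heap. To refresh $u$, we find the positions in its array whose coins succeed by drawing geometric gaps, and we keep those positions that hold active edges. By a Chernoff bound, with high probability no step has more than $2k$ successes. The value $z(e)$ can change only for these edges, for the at most $3k$ previously sampled edges at $u$, and for the at most $b$ pending edges at $u$. So a step takes time $O(k\log n)=\Ot(\eta^{-2})$, and an update causes at most two steps.

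Each update creates at most one pending edge, and each odd step removes $b$ of them. Thus $d$ updates cause at most $2d/b$ steps and take total time $\Ot(d+dk/b)=\Ot(d/\eta)$.
\end{proof}

\subsection{General Graphs}\label{sec:container}
We group the edges of $G$ by the power of two just below their weight and treat each group separately. The union of $\eps$-sparsifiers of the groups is an $\eps$-sparsifier of $G$, and an update affects only one group. This multiplies the size by $O(\log(2W))$. After scaling, we assume from now on that all weights lie in $[1,2)$.

Our building block is a structure that is constructed for a fixed edge set, and that may give up some edges when others are deleted.

\begin{definition}[Container]
Let $F$ be a set of edges that are present in $G$ at the same time. A \emph{$\gamma$-container} for $F$ is a data structure with the following behavior.
\begin{enumerate}
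\item The user reports deletions of edges of $F$. We write $F^\circ$ for the set of edges of $F$ that have not been reported.
\item The container keeps a set of \emph{covered} edges inside $F^\circ$. This set is initially $F$ and only shrinks. After each report, the container lists the edges that it has just uncovered.
\item The user may activate a covered edge, at most once for each edge, and may deactivate it later.
\item The container maintains a reweighted subgraph $H$ of the set $A$ of active edges, with $\Ot(n\gamma^{-2})$ edges. Whenever all active edges are covered,
\[
|x^TL(H)x-x^TL(A)x|\le\gamma\,x^TL(F^\circ)x\qquad\text{for all }x\in\mathbb{R}^n .
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:container}
There is $R=\polylog(n)$ such that, for every $\gamma\in(0,1)$, a $\gamma$-container can be built in time $\Ot(|F|)$ and has the following properties with high probability against an adaptive user. For every $d$, the first $d$ reports take time $\Ot(d)$ and uncover at most $Rd$ edges. Activating or deactivating an edge takes time $\Ot(\gamma^{-2})$ in the worst case and $\Ot(\gamma^{-1})$ amortized.
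\end{lemma}
\begin{proof}
The container consists of layers. A layer receives an edge set $F'$ with $|F'|>n$, takes charge of at least half of it, and passes the other edges to the next layer. The first layer receives $F$. Once at most $n$ edges remain, we keep them separately. They stay covered until they are reported, and they appear in $H$ with their own weights while they are active. There are at most $\lceil\log n\rceil$ layers.

\smallskip\noindent\emph{Building a layer.}
Let $\Delta\ge2$ be the power of two with $|F'|/n\le\Delta<2|F'|/n$. Split each vertex of degree $d$ in $F'$ into $\lceil d/\Delta\rceil$ \emph{copies}, and distribute its edges so that each copy gets at most $\Delta$. There are at most $n+2|F'|/\Delta\le3n$ copies, so the result is a $\Delta$-host $K$. We create a sampler for $K$, with an accuracy $\eta$ chosen below.

Next we form an unweighted graph $Y$. Each copy is replaced by a hypercube with $\Delta$ \emph{nodes}. Each edge of $K$ becomes a \emph{link} between the two corresponding hypercubes, in such a way that no two links share a node. The graph $Y$ has maximum degree at most $1+\log n$, and it has more than $n$ and at most $O(|F'|\log n)$ edges. Apply Lemma~\ref{lem:decomp} to $Y$ with $\phi=\Theta(\log^{-4}n)$, small enough that the number $\zeta$ of edges between clusters is at most $|F'|/18$.

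A copy is \emph{attached} to a cluster $C$ if $C$ contains at least $2\Delta/3$ nodes of its hypercube. In that case $|C|\ge2$. An edge of $K$ \emph{belongs} to $C$ if both of its ends are attached to $C$. The layer takes charge of the edges that belong to some cluster.

We count the other edges. The clusters divide each hypercube into parts. Choose a largest part in each hypercube and call the nodes outside it \emph{stray}. Every other part has at most $\Delta/2$ nodes. By the isoperimetric inequality for the hypercube, it has at least as many boundary edges in the hypercube as it has nodes. Hence there are at most $2\zeta$ stray nodes in total. An unattached copy has more than $\Delta/3$ stray nodes and at most $\Delta$ edges, so at most $6\zeta$ edges have an unattached end. If the ends of an edge are attached to different clusters, then its link either joins two clusters or ends in a stray node. This accounts for at most $3\zeta$ more edges. So at most $9\zeta\le|F'|/2$ edges are passed on.

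\smallskip\noindent\emph{Handling deletions.}
We run Lemma~\ref{lem:prune} on every cluster $C$ with $|C|\ge2$, and we also regard a node as pruned once it becomes isolated. Let $Y_C$ be the current graph on the unpruned nodes of $C$. The cluster initially has at least $|C|/2$ edges, and its degrees are $O(\log n)$. So there is an integer $\rho=\polylog(n)$ with the following property:
\begin{quote}
$(\ast)$\quad For each $i\le|C|/\rho$, the first $i$ deletions take time at most $\rho i$ and prune at most $\rho i$ nodes. After them, $Y_C$ is a $1/\rho$-expander without isolated nodes.
\end{quote}
When an edge $e$ is reported, we uncover it. Then, in each layer where the link of $e$ is an edge of some $Y_C$, we do the following.
\begin{enumerate}
\item[(a)] Uncover $\rho$ of the covered edges that belong to $C$, or all of them if there are fewer.
\item[(b)] If $C$ has already processed $\lfloor|C|/\rho\rfloor$ deletions, abandon $C$ for good. Otherwise delete the link from $Y_C$ and prune. For each newly pruned node, uncover three covered edges of this layer at the copy containing that node, or all of them if there are fewer.
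\end{enumerate}
By $(\ast)$, $d$ reports take time $\Ot(d)$ and uncover at most $Rd$ edges, where $R=O(\rho\log n)$.

At most $3|C|/(2\Delta)$ copies are attached to $C$, so fewer than $|C|$ edges belong to $C$. Since $\rho(\lfloor|C|/\rho\rfloor+1)>|C|$, rule (a) has uncovered all of them by the time $C$ is abandoned. Also, if a copy still has a covered edge of this layer, then by rule (b) fewer than $\Delta/3$ of its nodes have been pruned. Therefore such a copy is attached to a cluster $C$ that has not been abandoned, and at least $\Delta/3$ of its nodes lie in $Y_C$.

\smallskip\noindent\emph{The output.}
An active edge is made active in the sampler of the layer in charge of it. A sampler thus receives at most $2|F|\le n^3$ updates. The graph $H$ consists of the outputs of the samplers, with copies merged back into vertices, and the active edges that are kept separately. Its size and the update times follow from Theorem~\ref{thm:sampler}.

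Suppose that all active edges are covered. Fix $x\in\mathbb{R}^n$ and a layer. Give each copy $v$ the value $x_v$ of its original vertex, and let $y$ give this value to every node of its hypercube. For each cluster $C$ that has not been abandoned and has $Y_C$ nonempty, Lemma~\ref{lem:cheeger} provides $\mu_C$ with
\[
\sum_{a\in Y_C}(y_a-\mu_C)^2\le2\rho^2\,y^TL(Y_C)y .
\]
Put $\hat x_v=x_v-\mu_C$ if the copy $v$ has a covered edge of this layer and is attached to $C$, and put $\hat x_v=0$ for all other copies. Across each active edge of the layer, $\hat x$ and $x$ have the same difference. By Theorem~\ref{thm:sampler}, the error of the layer at $x$ is therefore at most
\[
\eta\Delta\|\hat x\|^2\ \le\ 3\eta\sum_C\sum_{a\in Y_C}(y_a-\mu_C)^2\ \le\ 6\eta\rho^2\sum_Cy^TL(Y_C)y\ \le\ 6\eta\rho^2\,x^TL(F^\circ)x .
\]
The last inequality holds because hypercube edges contribute zero, while the links in the graphs $Y_C$ correspond to distinct edges of $F^\circ$, each of weight at least $1$. We take $\eta=\gamma/(6\rho^2\lceil\log n\rceil)$ and sum over the layers.

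Finally, the input of each decomposition is fixed before its random bits are drawn, and pruning is deterministic. So adaptivity affects only the samplers, where Theorem~\ref{thm:sampler} allows it.
\end{proof}

To handle insertions, let $J=\lceil2\log n\rceil$ and $\gamma=\eps/(2J+2)$. We keep at most one $\gamma$-container for each index $j=0,\dots,J$, and write $A_j$ for its active set. The sets $A_j$ partition the edges of $G$, and $H$ is the union of the outputs of the containers. Updates are handled by Algorithm~\ref{alg:basic}.

\begin{algorithm}[t]
\KwIn{An insertion or deletion of an edge $e$}
\eIf{$e$ is inserted}{$N\gets\{e\}$\;}{
  Report $e$ to every container that was built for a set containing $e$\;
  Deactivate every edge that has been uncovered by the container in which it is active\;
  $N\gets$ the deactivated edges other than $e$\;
}
\ForEach{$f\in N$}{
  Find the smallest $j$ with $1+|A_0|+\dots+|A_j|\le2^j$\;
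  $F\gets\{f\}\cup A_0\cup\dots\cup A_j$, and discard the containers of indices $0,\dots,j$\;
  Build a container of index $j$ for $F$ and activate all its edges\;
}
\caption{{\bf Update-Basic}($e$)}\label{alg:basic}
\end{algorithm}

\begin{theorem}\label{thm:basic}
There is a fully dynamic algorithm that, with high probability against an adaptive adversary, maintains an $\eps$-sparsifier with $\Ot(n\eps^{-2}\log(2W))$ edges in amortized time $\Ot(\eps^{-1})$ per update.
\end{theorem}
\begin{proof}
Only polynomially many containers are built, so with high probability Lemma~\ref{lem:container} holds for all of them. After each update, all active edges are covered, and each set $F^\circ$ is contained in $G$. Summing the errors of the containers gives
\[
|x^TL(H)x-x^TL(G)x|\le(J+1)\gamma\,x^TL(G)x\le\eps\,x^TL(G)x .
\]
The size bound is immediate.

Call one iteration of the final loop a \emph{placement} of $f$. The index $j$ exists because $G$ has at most $2^J$ edges. A deletion is reported to at most $J+1$ containers, so $d$ updates cause at most $d(1+(J+1)R)$ placements. A placement at index $j$ costs $\Ot(2^j/\eps)$, including the later cost of deactivating its edges and discarding its output. If $j\ge1$, then by the minimality of $j$ more than $2^{j-1}$ edges of $F$ are either $f$ or move to a higher index. An edge moves up at most $J$ times between two placements of that edge. Hence the total time is $\Ot(1/\eps)$ times the number of placements, plus $\Ot(d)$ for the reports.
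\end{proof}

\section{An Improved Dynamic Algorithm}
We now bound the time of every single update. The sampler already has a worst-case bound. The two remaining sources of amortization are pruning and rebuilding, and we remove them in this order.

\subsection{Special Graphs}
First consider one container, whose underlying edge set only loses edges. We replace Lemma~\ref{lem:prune} by the following result.

\begin{lemma}[Worst-case expander pruning \cite{MPS25}]\label{lem:wcprune}
Given a $\phi$-expander with $m$ edges and an online sequence of at most $\phi m/\polylog(m)$ edge deletions, a deterministic algorithm maintains a growing vertex set $P$, initially empty, such that the current graph with $P$ removed is always a $\phi/\polylog(m)$-expander. Each deletion takes time $\phi^{-2}\polylog(m)$ in the worst case, and adds at most that many vertices to $P$.
\end{lemma}

We use this lemma only for $\phi=\Theta(\log^{-4}n)$ and maximum degree $O(\log n)$, and we can afford $\Ot(m)$ time to initialize it.

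\begin{lemma}\label{lem:wccontainer}
For a suitable $R=\polylog(n)$, Lemma~\ref{lem:container} holds with the additional property that each report takes time $\Ot(1)$ and uncovers at most $R$ edges.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:wcprune} in the construction of Lemma~\ref{lem:container}. A deleted link isolates at most two nodes, and a pruned node isolates at most $1+\log n$. So for a suitable $\rho=\polylog(n)$, property $(\ast)$ holds, and moreover each single deletion takes time at most $\rho$ and prunes at most $\rho$ nodes. Rules (a) and (b) then uncover at most $4\rho$ edges per layer for each report. The rest of the proof is unchanged.
\end{proof}

\subsection{General Graphs}
Keep $J=\lceil2\log n\rceil$ and $\gamma=\eps/(2J+2)$, and take $R$ from Lemma~\ref{lem:wccontainer}. Let $R_1=4(J+1)R+1$. Let $D$ be the power of two in $[4R_1,8R_1)$, and put $j_0=\log(4D)$.

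We use \emph{levels} $j=j_0,\dots,J$. Level $j$ divides the updates into \emph{periods} of length $\ell_j=2^j/D\ge4$. It has at most two $\gamma$-containers: the \emph{new} one, which is built in the current period, and the \emph{old} one, which was built in the previous period. Each edge of $G$ is either active in exactly one container, and then has the level of that container, or is \emph{loose}, and then has level $j_0-1$. The output $H$ is the union of the outputs of the containers and of the loose edges, which keep their own weights.

For each $j$ we store the edges of level at most $j$ in a persistent search tree \cite{DSST89}. At the start of a period of level $j$, we freeze the current version $F_j$ of this set in constant time. The new container is built for $F_j$. At the end of the period the old container is dropped and the new one becomes old. Each update is handled by Algorithm~\ref{alg:improved}.

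\begin{algorithm}[t]
\KwIn{An insertion or deletion of an edge $e$}
If $e$ is inserted, make it loose; if $e$ is deleted, deactivate it or remove it from the loose edges\;
\ForEach{level $j$}{
  If $e$ is deleted, report it to the old container if that container was built for a set containing $e$, and append it to the queue of the new container if $e\in F_j$\;
  If the first quarter of the period is over, report up to two queued edges to the new container\;
  Deactivate and make loose every edge of level $j$ that either container has just uncovered\;
}
\ForEach{level $j$}{
  In the first quarter of the period, do the next $\Ot(D)$ operations of building the new container\;
  In the second half of the period, scan the next $2D$ edges of $F_j$; if a scanned edge is in $G$, has level at most $j$ and is covered by the new container, remove it from its present place and activate it in the new container\;
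}
\caption{{\bf Update-Improved}($e$)}\label{alg:improved}
\end{algorithm}

\begin{lemma}\label{lem:schedule}
Suppose that all containers satisfy Lemma~\ref{lem:wccontainer}. Then the following hold after every update.
\begin{enumerate}
\item For $j_0-1\le j\le J$, at most $2^j$ edges have level at most $j$.
\item A container that has an active edge covers all its active edges, and all deletions from its edge set have been reported to it.
\item A container that is dropped has no active edges.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on time. By (1), $|F_j|\le2^j=D\ell_j$ at the start of each period. So the new container is complete after the first quarter, and the scan is complete at the end of the period. At the end of the first quarter the queue has at most $\ell_j/4$ edges. From then on it gains at most one edge and loses up to two in each update. It is therefore empty at the middle of the period, and it is empty after every later execution of Line 4. Edges are activated only in the second half, and only if they are covered. An active edge that its container uncovers is removed by Line 1 or Line 5. This proves (2).

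For (3), suppose that an edge is active in the old container of level $j$ at the end of a period. Old containers receive no edges, so the edge was active there during the whole period. In particular it lies in $F_j$. The new container never uncovered it, as it would then have been made loose. But then the scan moved it to the new container, a contradiction.

Claim (1) is trivial for $j=J$. For the other values, we fix a level $j$ and show that at most $2^{j-1}$ edges have level less than $j$. Let $t_0$ be the start of the last completed period of level $j$, or the start of the algorithm if no period is complete. At most $2\ell_j$ updates have taken place since $t_0$. Call an edge \emph{disturbed} if, since $t_0$, it has been inserted or has been uncovered by any container. In one update, each of at most $2(J+1)$ containers receives at most two reports. So the number of disturbed edges is at most $2\ell_jR_1\le2^{j-1}$.

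It remains to check that every edge $f$ of level less than $j$ is disturbed. This is clear if no period is complete, since $G$ starts empty. Otherwise suppose that $f$ is not disturbed. The level of an edge decreases only when a container uncovers it, so $f$ has had level less than $j$ ever since $t_0$. Thus $f$ belongs to the set frozen at time $t_0$, and it was covered when that set was scanned. The scan then gave it level $j$, a contradiction.
\end{proof}

We can now state our main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a graph on $n$ vertices with weights in $[1,W]$, initially empty, that undergoes $\mathrm{poly}(n)$ edge insertions and deletions. Suppose that each update is chosen by an adversary who sees all random bits drawn so far. There is an algorithm that, with high probability, explicitly maintains a reweighted subgraph $H$ of $G$ with $\Ot(n\eps^{-2}\log(2W))$ edges such that, after every update,
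\[
(1-\eps)L(G)\preceq L(H)\preceq(1+\eps)L(G).
\]
The update time is $\Ot(\eps^{-2})$ in the worst case and $\Ot(\eps^{-1})$ amortized.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:improved} separately on each weight group. Each container is built for a frozen set with new random bits. So a union bound shows that, with high probability, all containers satisfy Lemma~\ref{lem:wccontainer}.

Consider one group. By Lemma~\ref{lem:schedule}(3), the loose edges and the active sets of the current containers partition its edges. The loose edges are represented exactly, and so is an empty active set. By Lemma~\ref{lem:schedule}(2), every other container has error at most $\gamma\,x^TL(G)x$ at each vector $x$, where $G$ here denotes the group. There are at most $2J+2$ containers, so the total error is at most $\eps\,x^TL(G)x$. By Lemma~\ref{lem:schedule}(1) there are at most $2D=\Ot(1)$ loose edges, and each container outputs $\Ot(n\eps^{-2})$ edges.

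One update causes $O(J)$ reports, $\Ot(JD)$ operations of building, and $O(R_1+JD)$ activations and deactivations. Each change of level updates $O(J)$ persistent trees. All these counts are $\Ot(1)$, so the time bounds follow from Lemmas~\ref{lem:container} and~\ref{lem:wccontainer}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADK16} I.~Abraham, D.~Durfee, I.~Koutis, S.~Krinninger, and R.~Peng. On fully dynamic graph sparsifiers. In \emph{FOCS}, 2016.
\bibitem{ACK16} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P. Woodruff, and Q.~Zhang. On sketching quadratic forms. In \emph{ITCS}, 2016.
\bibitem{BST19} N.~Bansal, O.~Svensson, and L.~Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. In \emph{FOCS}, 2019.
\bibitem{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.}, 41, 2012.
\bibitem{BK96} A.~A. Bencz\'ur and D.~R. Karger. Approximating $s$-$t$ minimum cuts in $\Ot(n^2)$ time. In \emph{STOC}, 1996.
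\bibitem{BS80} J.~L. Bentley and J.~B. Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J. Algorithms}, 1, 1980.
\bibitem{BBG22} A.~Bernstein, J.~van den Brand, M.~Probst Gutenberg, D.~Nanongkai, T.~Saranurak, A.~Sidford, and H.~Sun. Fully-dynamic graph sparsifiers against an adaptive adversary. In \emph{ICALP}, 2022.
\bibitem{BL06} Y.~Bilu and N.~Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica}, 26, 2006.
\bibitem{BN04} B.~Bollob\'as and V.~Nikiforov. Hermitian matrices and graphs: singular values and discrepancy. \emph{Discrete Math.}, 285, 2004.
\bibitem{CQWZ14} J.~Chen, B.~Qin, D.~P. Woodruff, and Q.~Zhang. A sketching algorithm for spectral graph sparsification. arXiv preprint, December 2014.
\bibitem{Chu97} F.~R.~K. Chung. \emph{Spectral Graph Theory}. AMS, 1997.
\bibitem{DS87} P.~F. Dietz and D.~D. Sleator. Two algorithms for maintaining order in a list. In \emph{STOC}, 1987.
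\bibitem{DGL25} M.~Ding, A.~Garces, J.~Li, H.~Lin, J.~Nelson, V.~Shah, and D.~P. Woodruff. Space complexity of minimum cut problems in single-pass streams. In \emph{ITCS}, 2025.
\bibitem{DSST89} J.~R. Driscoll, N.~Sarnak, D.~D. Sleator, and R.~E. Tarjan. Making data structures persistent. \emph{J. Comput. Syst. Sci.}, 38, 1989.
\bibitem{Fre75} D.~A. Freedman. On tail probabilities for martingales. \emph{Ann. Probab.}, 3, 1975.
\bibitem{HMR26} B.~Haeupler, S.~Mitrovi\'c, S.~Ramachandran, W.-H. Sheu, and R.~Tarjan. Dynamic construction of the Lov\'asz local lemma. Preprint, 2026.
\bibitem{LO88} C.~Levcopoulos and M.~H. Overmars. A balanced search tree with $O(1)$ worst-case update time. \emph{Acta Informatica}, 26, 1988.
\bibitem{LNSW26} Y.~P. Liu, H.-A. Nguyen, V.~Shah, and D.~P. Woodruff. A nearly optimal min-cut algorithm for dynamic streams. arXiv:2610.34097, 2026.
\bibitem{MPS25} S.~Meierhans, M.~Probst Gutenberg, and T.~Saranurak. Expander pruning with polylogarithmic worst-case recourse and update time. In \emph{SODA}, 2026.
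\bibitem{MT10} R.~A. Moser and G.~Tardos. A constructive proof of the general Lov\'asz local lemma. \emph{J. ACM}, 57, 2010.
\bibitem{OL81} M.~H. Overmars and J.~van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. \emph{Inf. Process. Lett.}, 12, 1981.
\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: Faster, stronger, and simpler. In \emph{SODA}, 2019.
\bibitem{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 40, 2011.
\bibitem{ST11} D.~A. Spielman and S.-H. Teng. Spectral sparsification of graphs. \emph{SIAM J. Comput.}, 40, 2011.
\end{thebibliography}

\appendix
\section{Appendix}
\subsection{From Pairs of Sets to the Spectral Norm}
\begin{proof}[Proof of Lemma~\ref{lem:norm}]
Let $x$ be a nonnegative vector with sorted coordinates $x_{(1)}\ge\dots\ge x_{(N)}$, and put $x_{(N+1)}=0$. Let $S_i$ be the set of positions of the $i$ largest coordinates. Then $x=\sum_i(x_{(i)}-x_{(i+1)})\one_{S_i}$. Summation by parts and the Cauchy--Schwarz inequality give
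\[
\sum_i(x_{(i)}-x_{(i+1)})\sqrt{i}=\sum_ix_{(i)}\bigl(\sqrt i-\sqrt{i-1}\bigr)\le\sum_i\frac{x_{(i)}}{\sqrt i}\le\|x\|\sqrt{1+\ln N}.
\]
Expanding two nonnegative vectors $x$ and $y$ in this way, we obtain $|x^TMy|\le\alpha(1+\ln N)\|x\|\|y\|$. A general vector is the difference of its positive and negative parts, whose norms add up to at most $\sqrt2$ times its norm. Splitting both $x$ and $y$ therefore loses a factor of $2$.
\end{proof}

\end{document}
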